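\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{maintheorem}{\normalfont\bfseries Main Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\bip}{bip}
\newcommand{\wt}{\widetilde}

\title{The collapse threshold for random groups at density one half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group with $m\geq2$ generators and $n$ random relators of length $\ell$ changes from infinite hyperbolic to finite when $n$ is roughly $(2m-1)^{\ell/2}$. The known bounds on this transition differ by a factor larger than $\exp(\ell^{2/3})$. We locate it up to a factor $\ell^{o(1)}$: it takes place at $n=(2m-1)^{\ell/2}\ell^{-3}$.
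\end{abstract}

\maketitle

\section{Introduction}

How many relations can a free group bear before it collapses? For typical relations, the question is made precise by Gromov's density model. Fix $m\geq2$, put $q=2m-1$, and write $\log$ for the logarithm to base $q$. Choose cyclically reduced words $r_1,\ldots,r_n$ of length $\ell$ independently and uniformly, and let
\[
G=\langle a_1,\ldots,a_m\mid r_1,\ldots,r_n\rangle .
\]
The density is $(\log n)/\ell$. An event holds asymptotically almost surely (a.a.s.) if its probability tends to one as $\ell\to\infty$.

The basic theorem of the subject \cite{Gr93,Ol04} says that $G$ is a.a.s.\ infinite hyperbolic at each fixed density below $1/2$, and has order at most two at each fixed density above $1/2$. What happens at the critical density is one of the open problems in Ollivier's survey \cite[\S IV.a]{Ol05}.

The best bounds we know of are in the paper of Duchin, Jankiewicz, Kilmer, Leli\`evre, Mackay and S\'anchez \cite{DJK16}. Refining an argument of Kozma, they show that $G$ collapses when
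\[
n\geq q^{\ell/2}\ell^{-1/4}\log\ell ,
\]
and they prove that $G$ is infinite hyperbolic when
\[
n\leq q^{\ell/2-10^5\ell^{2/3}(\log\ell)^{1/3}} .
\]
This leaves open whether the correction to $q^{\ell/2}$ is polynomial, and whether hyperbolicity and infiniteness are lost on the same scale. We answer both questions and determine the exponent.

\begin{maintheorem}
Let $m\geq2$ and $\epsilon>0$.
\begin{enumerate}
\item If $n\geq q^{\ell/2}\ell^{-3+\epsilon}$, then a.a.s.\ $G$ has order at most two.
\item If $n\leq q^{\ell/2}\ell^{-3-\epsilon}$, then a.a.s.\ $G$ is infinite, torsion-free and hyperbolic, and its presentation complex is aspherical.
\end{enumerate}
Thus the transition occurs at density $\frac12-(3+o(1))\frac{\log\ell}{\ell}$.
\end{maintheorem}

Our starting point is the argument by which Jeong and Youn characterize free unitary quantum groups \cite{JY26}. Their problem is also critical at the square root of the number of words. They multiply a fixed number of conjugates of a relation, let the lengths vary, and show by counting colliding pairs that the free length parameters give a true polynomial excess. We apply this mechanism to products of $F$ conjugates of random relators. There are now $3F-6$ free parameters, which gives (1). For (2), we show that no diagram gains more than about three parameters per face, even if it uses its relators many times.

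Ordering the relators of a diagram by multiplicity is due to Gromov and Ollivier \cite{Gr93,Ol04}. Counting planar diagrams of growing size was used by Luria and Peled for random $2$-complexes \cite{LP22}. Ribbon graphs with edge lengths appear in related counting problems in \cite{CW13,CCN26}.

\subsection*{AI tools disclosure} This paper was written by an AI system and has not been refereed.

\section{Preliminaries}

Throughout, $\lambda=\log\ell$, and $\ell$ is sufficiently large.

\subsection{Patterns and descriptions}

We regard relators as cyclic words. A \emph{position} is a relator together with an element of $\mathbb Z/\ell$. A \emph{match} of length $s\leq\ell$ is either a list of pairs of positions $(p+i,p'+i)_{0\leq i<s}$ required to carry equal letters, or a list $(p+i,p'-i)_{0\leq i<s}$ required to carry inverse letters. The two intervals of positions are its \emph{sides}.

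A \emph{pattern} $\Pi$ is a set of matches among $k\geq1$ numbered words of length $\ell$. The matched pairs form a graph on the $k\ell$ positions, and $\rk\Pi$ is the number of edges in a spanning forest of this graph. Then
\begin{equation}\label{prob}
\mathbb P(k\text{ given relators satisfy }\Pi)\leq2^kq^{-\rk\Pi}.
\end{equation}
Indeed, reveal $k$ uniform reduced words letter by letter. A letter that is not the first in its component is forced, which has conditional probability at most $1/q$. Conditioning a word to be cyclically reduced costs a factor at most two.

Fix a randomized procedure, independent of the relators, that outputs a pattern. A run of it is a \emph{description}, and its \emph{cost} is $-\log$ of its probability. A uniform choice among $N$ options costs $\log N$, and an arbitrary integer $i\geq0$ can be chosen at cost $O(\log(i+2))$. Our procedure first tosses a coin. It then either lists the matches one by one, or follows the steps of Lemma~\ref{cost}.

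\begin{lemma}\label{typical}
If $n\leq q^{\ell/2}\ell^{-3}$, then a.a.s.\ the following hold.
\begin{enumerate}
\item The relators satisfy no match of length $\ell$, except those pairing each position with itself.
\item Suppose that a set of $k$ relators has $N$ orderings, each satisfying a pattern of rank at least $\rho$ with a description of cost at most $\kappa$. Then
\[
\rho\leq k\log(2n)+\kappa-\log N+\log\lambda .
\]
\item If $k\leq\ell^3$ relators satisfy a pattern $\Pi$ with $a$ matches, then $\rk\Pi\leq k\ell/2+O(\lambda a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A cyclically reduced word is never a rotation of its inverse. Hence, by \eqref{prob}, (1) fails with probability $O(n^2\ell q^{-\ell}+n\ell q^{-\ell/2})=o(1)$.

Next, sum $(2n)^{-k}q^{\mathrm{rank}-\mathrm{cost}}$ over all descriptions and all tuples of distinct relators satisfying the pattern described. By \eqref{prob}, the expectation is at most one. So the sum is a.a.s.\ at most $\lambda$, which implies (2). Listing $a$ matches costs $O(\lambda a+\log(k+2))$, so (3) follows from (2).
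\end{proof}

\subsection{Strips and ribbon graphs}

A \emph{system of strips} on a set of relators is a family of satisfied matches, called strips, whose sides are pairwise disjoint. Take a disc for each relator, and attach a rectangle along the two sides of each strip. This gives a ribbon graph $S$, possibly non-orientable. The other two sides of a rectangle are its \emph{ends}.

A boundary circle of $S$ alternates between ends and \emph{gaps}, that is, arcs on the discs. A gap may contain no letters, and an isolated vertex has a single gap. Reading the gaps assigns a word to each circle.

Write $v,E,b,c$ and $\bip$ for the numbers of vertices, edges, boundary circles, components and bipartite components. The Euler genus $g\geq0$ is given by
\begin{equation}\label{euler}
v-E+b=2c-g .
\end{equation}

\begin{lemma}\label{ribbon}
For each ordering of its components $K$, the system $S$ has a description that numbers the relators component by component and costs at most
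\[
\lambda\bigl(E(S)+\bip(S)\bigr)+O\Bigl(\sum_{\textup{gaps }\gamma}\log(2+|\gamma|)+\sum_Kg(K)\log(2+E(K))\Bigr).
\]
\end{lemma}

\begin{proof}
Cap the circles of a component with discs, and delete the edges dual to a spanning tree of the dual graph. What remains has one face, and consists of a spanning tree and $g$ further edges. The plane tree and the orientations of its vertices cost $O(v)$. Each further edge costs $O(\log(2+E))$. The deleted edges are non-crossing chords of the face, and cost $O(E)$ in total.

Next give the gap lengths. The strip lengths then satisfy one linear equation for each relator. The matrix of this system is the unsigned incidence matrix, with loops counted twice, and it has rank $v-\bip$. So $E-v+\bip$ of the lengths determine the others. Each of these costs $\lambda$, and so does the location of the initial letter on each of the $v$ relators.
\end{proof}

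\subsection{Gluings and pictures}

A \emph{gluing} $P$ consists of $F$ disjoint discs in the sphere and disjoint arcs between them, called \emph{edges}. Each disc has $\ell$ \emph{slots}, which spell a relator or its inverse clockwise. Thus each slot lies over a position. An edge joins two slots with inverse letters, and no slot is used twice. Unused slots are \emph{free}, and $\partial P$ is their number. We identify gluings that differ only in how the edges are drawn.

A \emph{band} is a maximal family of parallel edges, that is, of edges consecutive at both ends. We draw these side by side. Each band lies over a satisfied match.

Suppose that $s,s'$ are joined, and that the slot $u$ after $s$ and the slot $u'$ before $s'$ have inverse letters but are not joined. A \emph{zip} joins $u$ to $u'$ alongside the edge $ss'$, and joins their former partners to each other. If there is only one former partner, it becomes free. This preserves planarity and does not increase $\partial P$.

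We call $P$ \emph{tight} if no sequence of zips, including the empty one, gives an edge with both slots over the same position. Deleting discs preserves tightness.

Gluings are the pictures of combinatorial group theory with their boundary arcs removed, and zips are bridge moves. We use the following standard facts \cite{Pr91}. A word is a product of $F$ conjugates of relators and their inverses exactly when it bounds a picture with $F$ discs. Every element of $\pi_2$ of the presentation complex is represented by a picture without boundary arcs. Bridge moves preserve the boundary word and the homotopy class, and so does the cancellation of two discs joined at the same position. Consequently, a picture with the fewest discs for its boundary word or homotopy class is tight.

\begin{lemma}\label{local}
Fix $\delta\in(0,1)$. Suppose that $\partial P\geq\delta F$ for every tight gluing with $F\leq\lambda\ell^2$ discs. Then $G$ is hyperbolic and its presentation complex is aspherical.
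\end{lemma}

\begin{proof}
By \cite[Theorem 2]{LT80}, one can delete $O(F/\sqrt L)$ vertices from a planar graph with $F$ vertices so that all remaining components have at most $L$ vertices. Apply this to an arbitrary tight gluing, with $L=\lambda\ell^2$. We delete $o(F/\ell)$ discs and create $o(F)$ free slots. The hypothesis applies to each component, so $\partial P\geq\delta F/2$. Therefore $\pi_2$ vanishes, and each word $w$ trivial in $G$ has area at most $2|w|/\delta$.
\end{proof}

\section{Proof of the main theorem}

We begin with the collapse. Adding relators passes to a quotient, so we may assume that $\epsilon<1$ and $n=\lceil q^{\ell/2}\ell^{-3+\epsilon}\rceil$. Fix two letters $a,a'$ and an even integer $h\geq4$ such that $F=h+2>6/\epsilon$. Until Theorem~\ref{collapse}, constants may depend on $h$.

Place two discs at the poles of the sphere and discs $D_i$, $i\in\mathbb Z/h$, on the equator. Join $D_i$ to the poles by bands of $x_i$ and $y_i$ edges, and to $D_{i+1}$ by a band of $z_i$ edges. For $1\leq i<h$, choose any integers with
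\[
\Bigl|x_i-\frac\ell h\Bigr|\leq\frac{\ell}{10h^2},\qquad
\Bigl|z_i-\frac{(h-2)\ell}{2h}\Bigr|\leq\frac{\ell}{10h^2},
\]
and determine the other lengths by
\[
\sum_ix_i=\ell,\qquad\sum_iz_i=\frac{(h-2)\ell}2,\qquad y_i=\ell-x_i-z_{i-1}-z_i .
\]
Then every disc has $\ell$ slots, and every band has at least $\ell/(2h)$ edges. A \emph{scheme} is such a choice together with an initial slot on each disc. The number of schemes has order $\ell^{2h-2+F}=\ell^{3F-6}$.

An $F$-tuple of words \emph{fits} a scheme if all edges join inverse letters, except that the middle edge between $D_1$ and $D_2$ joins $a$ to $a'^{-1}$. Cutting this edge exhibits $aa'^{-1}$ as a product of $F$ conjugates of the words or their inverses.

Give each disc its own set of $\lfloor n/F\rfloor$ relators, with these sets disjoint. Let $Z$ count the pairs consisting of a scheme and a tuple of relators, one from each set, that fits it.

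\begin{lemma}\label{moments}
For some $c>0$, we have $\mathbb EZ\geq c\ell^{\epsilon F-6}$ and $\operatorname{Var}Z\leq\lambda^{O(1)}\mathbb EZ$.
\end{lemma}

\begin{proof}
The dual graph of a scheme is a subdivided prism. Label its $3h$ paths by reduced words, with three distinct letters leaving each trivalent vertex. Next to the exceptional edge, use letters compatible with both $a$ and $a'$. It is enough to prescribe boundedly many letters, and there are at least $q^{s-3}$ reduced words of length $s\geq3$ with given first and last letters. So at least $q^{F\ell/2-O(1)}$ tuples of cyclically reduced words fit each scheme. Hence
\[
\mathbb EZ\geq c\,\ell^{3F-6}(nq^{-\ell/2})^F\geq c\,\ell^{\epsilon F-6}.
\]

The variance is at most the sum of the joint probabilities of two terms of $Z$ whose tuples agree on a nonempty set of discs.

\smallskip\noindent
Case 1: the tuples differ on exactly $k$ discs, where $0<k<F$. Some band joins these discs to the others. Given the first tuple, at least $k\ell/2+\ell/(4h)-1$ letters of the $k$ new relators are forced. There are at most $\ell^{3F}n^k$ choices for the second term, and $n\leq q^{\ell/2}$. As in \eqref{prob}, the total contribution is $o(\mathbb EZ)$.

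\smallskip\noindent
Case 2: the tuples are equal. Let $\Delta$ be the number of positions that have different partners in the two schemes. These positions lie on alternating cycles of length at least four. So the two schemes together impose a pattern of rank at least $F\ell/2+\Delta/4-2$. The pairs with $\Delta>\lambda^2$ therefore contribute $O(\ell^{6F}q^{-\lambda^2/4})=o(1)$.

A scheme is determined by the intervals that its bands occupy on the discs, and each interval changes by at most $\Delta$ positions. Thus the pairs with $\Delta\leq\lambda^2$ contribute at most $\lambda^{O(1)}\mathbb EZ$.
\end{proof}

\begin{theorem}\label{collapse}
If $n\geq q^{\ell/2}\ell^{-3+\epsilon}$, then a.a.s.\ $|G|\leq2$.
\end{theorem}

\begin{proof}
By Lemma~\ref{moments} and Chebyshev's inequality, a.a.s.\ $Z>0$, so that $a=a'$ in $G$. This applies to each of the finitely many pairs of letters, including inverse pairs.
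\end{proof}

We turn to hyperbolicity. From now on, $n=\lfloor q^{\ell/2}\ell^{-3-\epsilon}\rfloor$ and the conclusions of Lemma~\ref{typical} hold. Fix $\delta\in(0,1/3)$, to be chosen at the end, and suppose that $P$ is a tight gluing with
\begin{equation}\label{bad}
1\leq F\leq\lambda\ell^2,\qquad\partial P<\delta F .
\end{equation}
Constants in $O(\cdot)$ now depend only on $m$. Terms $o(\cdot)$ may depend on $\delta$, but are uniform in $P$.

Any such $P$ has at most $4F$ bands. Indeed, in the planar ribbon graph of discs and bands, a circle without free slots contains at least three ends. This follows from reducedness, maximality of bands, tightness and Lemma~\ref{typical}(1). So \eqref{euler} gives at most $3F+3\partial P$ bands.

Let $\mu(r)$ be the number of discs labelled by $r^{\pm1}$, and put $\mu(p)=\mu(r)$ for a position $p$ of $r$. We ignore relators with $\mu(r)=0$. The \emph{layers} are the sets
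\[
A_\tau=\{r:\mu(r)\geq\tau\},\qquad\text{with}\quad\sum_{\tau=1}^F|A_\tau|=F .
\]
We shall construct patterns on the layers, of total rank about $F\ell/2$ and total net cost at most about $3\lambda F$. This will contradict Lemma~\ref{typical}(2).

The first step is to show that a position is almost always glued to the same partner. Let $\nu(p,p')$ count the edges between slots over $p$ and over $p'$, and put
\[
\phi(p)=1-\max_{p'}\frac{\nu(p,p')}{\max(\mu(p),\mu(p'))}.
\]

\begin{lemma}\label{rigid}
We have $\sum_p\mu(p)\phi(p)=O(\lambda^2F)$.
\end{lemma}

\begin{proof}
Order the positions by $\mu$, breaking ties arbitrarily. Each edge has a lower and an upper position, of multiplicities $\mu_-\leq\mu_+$.

Choose one disc uniformly for each relator. For real $\tau>0$, form a pattern on $A_\tau$ from the bands that meet a chosen disc and have both labels in $A_\tau$. Its rank is at least the number of positions whose chosen slot is joined to a higher position. Apply Lemma~\ref{typical}(3), take expectations, and integrate against $\ln(F/\tau)\,d\tau$ over $(0,F]$. We have $\int_0^\mu\ln(F/\tau)\,d\tau=\mu\Psi(\mu)$, where $\Psi(\mu)=1+\ln(F/\mu)=O(\lambda)$. The result is
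\[
\sum_{\text{edges}}\Psi(\mu_-)\leq\frac12\sum_{\text{slots}}\Psi(\mu)+O(\lambda^2F).
\]
Free slots contribute $O(\lambda F)$, and $\Psi(\mu_-)-\Psi(\mu_+)=\ln(\mu_+/\mu_-)$. Therefore
\[
V:=\sum_{\text{edges}}\Bigl(1-\frac{\mu_-}{\mu_+}\Bigr)\leq\sum_{\text{edges}}\ln\frac{\mu_+}{\mu_-}=O(\lambda^2F).
\]

Now choose two independent discs for each relator, and form the patterns in the same way. Let $\mathcal D(p)$ be the event that the two chosen slots over $p$ are not both joined to one common position. Its probability is $1-\sum_{p'}\pi(p,p')^2$, where $\pi(p,p')=\nu(p,p')/\mu(p)$. For $p$ in $A_\tau$, let $\mathcal B_\tau(p)$ be the event that one of these slots is free or is joined to a position outside $A_\tau$. The component $C(p)$ of $p$ in the pattern satisfies
\[
\frac1{|C(p)|}\leq\frac12-\frac16\mathbf 1_{\mathcal D(p)}+\frac23\mathbf 1_{\mathcal B_\tau(p)} .
\]
The left side sums over $p$ to $|A_\tau|\ell-\mathrm{rank}$. Apply Lemma~\ref{typical}(3), take expectations, and sum over integers $\tau$. Since $\sum_{\tau,p}\mathbb P(\mathcal B_\tau(p))\leq2(\partial P+V)$, we obtain
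\[
U:=\sum_p\mu(p)\,\mathbb P(\mathcal D(p))=O(\lambda^2F).
\]
Finally, $1-\phi(p)\geq\sum_{p'}\pi(p,p')^2\min(1,\mu(p)/\mu(p'))$. This gives $\sum_p\mu(p)\phi(p)\leq U+V$.
\end{proof}

For a match $\sigma$ between relators $r$ and $r'$, put $M_\sigma=\max(\mu(r),\mu(r'))$.

\begin{lemma}\label{strips}
There are a system of strips $S$ on $A_1$ and a number $\eta=\lambda^{-\alpha}$, with $\alpha\geq3$ bounded in terms of $\delta$, with the following properties. After some zips, $P$ contains $\nu_\sigma$ disjoint families of parallel edges lying exactly over each strip $\sigma$, called its \emph{lifts}, and:
\begin{enumerate}
\item $\sum_\sigma M_\sigma\leq48F$, and $\phi_\sigma:=1-\nu_\sigma/M_\sigma\leq\eta$ for all $\sigma$;
\item the strips with $\phi_\sigma>\eta^2$, called \emph{weak}, satisfy $\sum M_\sigma\leq\delta F$;
\item the slots outside the lifts, called \emph{loose}, number $O(\lambda^2F/\eta)$;
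\item every circle of $S$ whose word is freely trivial contains at least three ends.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\theta\in[1/4,1/3]$, call a pair rigid if $\nu(p,p')>(1-\theta)\max(\mu(p),\mu(p'))$. Rigid pairs are disjoint. Each lies in a unique maximal satisfied match, within which the rigid pairs form runs.

Along such a match, $\nu$ counts the bands covering a pair. Its total increase, starting from zero, is thus at most the number of bands over the match. So the integral over $\theta$ of $\sum_{\text{runs}}M_\sigma$ is at most $4F$. Fix $\theta$ for which this sum is at most $48F$.

Let $\nu_\sigma$ be the maximum of $\nu$ on $\sigma$. For one of the numbers $\eta=\lambda^{-3\cdot2^i}$, $0\leq i\leq48/\delta$, the runs with $\phi_\sigma\in(\eta^2,\eta]$ have $\sum M_\sigma\leq\delta F$. Discard the runs with $\phi_\sigma>\eta$, and take the others as strips.

A circle with at most one end has a nontrivial word, because relators are cyclically reduced. If a circle with two ends has a trivial word, then its two gaps match. The two ends belong to different strips, by Lemma~\ref{typical}(1). Merge these strips and the gaps into one strip, again taking $\nu_\sigma$ to be the maximum of $\nu$ on it. Repeating this gives (4), and preserves (1) and (2).

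For each strip, take the $\nu_\sigma$ edges over a pair attaining the maximum, and zip each of them along the whole strip. The intended lifts occupy disjoint sets of slots, so no zip destroys an edge of another lift.

If $p$ lies in a retained run, at most $\mu(p)\phi(p)$ slots over $p$ are loose. Every other position has $\phi(p)>\eta$. So (3) follows from Lemma~\ref{rigid}.
\end{proof}

Replace $P$ by the zipped gluing, which is still tight and satisfies \eqref{bad}. Its discs and lifts form a planar ribbon graph $\wt S$. We call the boundary circles of $\wt S$ \emph{curves}, and its complementary regions \emph{holes}.

A \emph{defect} is an interval of a disc that lies over a side of a strip and is not occupied by a lift. A strip $\sigma$ has at most $2\phi_\sigma M_\sigma$ defects. Removing the defects cuts the curves into \emph{stretches}, each of which runs over a circle of $S$. A stretch is either a whole curve or an arc, and there are as many arcs as defects.

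Put $\Lambda=\lceil\lambda^3/\eta\rceil$, so that $\log\Lambda=o(\lambda)$. For a component $K$ of $S$, let $\mu(K)=\min_{r\in K}\mu(r)$. Counting only objects in or over $K$, let
\[
X_K=\#\text{defects}+\#\text{free slots}+\sum_{\sigma\text{ weak}}M_\sigma+\frac{\#\text{loose slots}}{\Lambda}.
\]
By Lemma~\ref{strips},
\begin{equation}\label{X}
X:=\sum_KX_K\leq3\delta F .
\end{equation}

We now partition the positions into \emph{tiles}, and define the \emph{nodes} of $P$ over each tile. Each node consists of some number $d\geq1$ of \emph{turns}, and a turn passes once over its tile. To subdivide an arc or circle with more than $\Lambda$ letters means to cut it into pieces with between $\Lambda/3$ and $\Lambda$ letters. Shorter arcs are left whole.
\begin{enumerate}
\item[(a)] A circle of $S$ is \emph{small} if it has at most $\Lambda$ letters and no end of a weak strip. Each small circle is a tile. Its nodes are the stretches over it, each trimmed to the largest whole number $d$ of turns and discarded if $d=0$.
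\item[(b)] From the other circles, remove the ends of weak strips and subdivide what remains. The pieces are tiles. A node is a complete passage of a stretch over a piece, and has $d=1$.
\item[(c)] Subdivide each side of each strip into tiles. A node is the part of a defect over such a tile, and has $d=1$.
\end{enumerate}
A node of type (a) that is a closed stretch is \emph{regular}, and so is the curve that it forms. All other nodes and curves are \emph{exceptional}. Let $\mu(t)$ be the number of turns over the tile $t$. Then $\mu(t)\leq\mu(r)$ for each relator $r$ that $t$ visits.

\begin{lemma}\label{tiles}
\begin{enumerate}
\item There are $O(X_K)$ exceptional nodes and curves over $K$, and $\sum_t\mu(t)=O(F)$.
\item Only $O(F)$ loose slots lie outside the nodes.
\item Let $t$ be a circle of $K$. If $t$ is small, then $\mu(K)\leq\mu(t)+X_K$. Otherwise $\mu(K)\leq X_K$.
\end{enumerate}
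\end{lemma}

\begin{proof}
An exceptional node comes from a stretch that is an arc and lies over a small circle, or is a whole defect, or begins at a corner of a weak strip, or has at least $\Lambda/3$ loose slots. An exceptional curve contains a defect or a node of type (b). Each turn of type (a) crosses an end of a lift, and there are $O(F)$ lifts. This proves (1).

Loose slots are left out only at the extremities of stretches, at most $\Lambda$ at each, and only where the adjacent defect belongs to a strip that is not weak. There are $O(\eta^2F)$ such defects, and $\Lambda\eta^2=O(1)$. This proves (2).

A point of a gap has at least $\mu(K)$ preimages, and trimming a stretch removes at most one. A circle that is not small meets a weak strip or has more than $\Lambda\mu(K)$ loose slots over it. This proves (3).
\end{proof}

Let $S_\tau$ and $K_\tau$ be the subsystems of $S$ and $K$ induced on $A_\tau$. All sums over $\tau$ below are over positive integers. Let $\wt K$ be the part of $\wt S$ over $K$. Write $b(Y)$ for the number of curves bounding a hole $Y$, and put
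\[
B_K=\sum_{\text{nodes over }K}(d-1),\qquad B=\sum_KB_K,\qquad H=\sum_Y\max(b(Y)-2,0).
\]
Both $B$ and $H$ are $O(F)$.

The components of $\wt S$ and the holes are the vertices of a tree whose edges are the curves. Root this tree at a component of $\wt S$. Each hole then has one \emph{outer} curve, on the side of the root. The other curves are \emph{inner}, and distinct inner curves belong to distinct components of $\wt S$.

\begin{lemma}\label{budget}
For each component $K$ of $S$,
\begin{equation}\label{genus}
\sum_\tau g(K_\tau)+2c(\wt K)+B_K\leq2\mu(K)+O(X_K).
\end{equation}
Moreover,
\begin{equation}\label{three}
\sum_\tau\bigl(E(S_\tau)+\bip(S_\tau)\bigr)\leq3F-4H-B+O(X).
\end{equation}
\end{lemma}

\begin{proof}
For $\tau\leq\mu(K)$ we have $K_\tau=K$. For larger $\tau$, each component of $K_\tau$ meets a strip with only one of its relators in $A_\tau$. A strip between $r$ and $r'$ has this property in $|\mu(r)-\mu(r')|$ layers, which is at most its number of defects. Hence
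\begin{equation}\label{upper}
\sum_{\tau>\mu(K)}c(K_\tau)\leq X_K .
\end{equation}
Also $\sum_\tau v(K_\tau)=v(\wt K)$ and $\sum_\tau E(K_\tau)\leq E(\wt K)+X_K$. A small circle $t$ is a circle of $K_\tau$ whenever $\tau\leq\mu(t)$, so
\[
\sum_\tau b(K_\tau)\geq\sum_{t\subset K\text{ small}}\mu(t)\geq b(\wt K)+B_K-O(X_K).
\]
Sum \eqref{euler} over the layers and compare with \eqref{euler} for $\wt K$, which has genus zero. This gives \eqref{genus}.

Let $j(t)$ be the number of ends on a small circle $t$. Put $j^*=j-1$ if $j$ is even and $j^*=j$ otherwise, so that $j^*\geq1$. In a bipartite component, every circle has an even number of ends. So \eqref{upper} and Lemma~\ref{tiles}(3) give
\[
\beta:=\sum_\tau\bip(S_\tau)\leq\sum_{t\text{ small},\ j(t)\text{ even}}\mu(t)+O(X).
\]
Counting the ends of lifts gives $2E(\wt S)\geq\sum_{t\text{ small}}j(t)\mu(t)$. Therefore
\[
2E(\wt S)-\beta\geq\sum_{\text{regular curves}}j^*+B-O(X).
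\]
Now $3F=3E(\wt S)-3b(\wt S)+6c(\wt S)$ and $c(\wt S)\geq\sum_Y(b(Y)-1)$. It follows that
\[
3F-E(\wt S)-\beta\geq B-O(X)+\sum_Y\Bigl(3b(Y)-6+\sum_{\text{regular curves of }Y}j^*\Bigr).
\]
If $b(Y)\geq2$, the last summand is at least $4(b(Y)-2)$ minus the number of exceptional curves of $Y$.

Suppose that $b(Y)=1$, and that the curve is regular and has no free slots. Its slots are then paired inside a disc. So its word is freely trivial, and this word is a power of the word of the circle below it. By Lemma~\ref{strips}(4), $j^*\geq3$, and the summand is nonnegative. The other holes with $b(Y)=1$ number $O(X)$, and each contributes at least $-3$. This proves \eqref{three}.
\end{proof}

We can now define the patterns. In each hole, consider the edges of $P$ that join different nodes. Shrinking each node to a point makes these into a plane multigraph without loops. In each connected component, taken by itself, merge edges that bound a two-sided face. We call the resulting classes \emph{contacts}. A component with $v\geq3$ nodes has at most $3v-6$ contacts, and one with two nodes has one contact.

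The edges of a contact are consecutive around each of its nodes in this multigraph. On a regular node, choose the starting point of the turns so that no contact wraps around it. Then, at each node,
\begin{equation}\label{incidence}
\#\{(\text{turn},\text{contact meeting it})\}\leq\#\text{contacts}+d-1,
\end{equation}
with one more allowed if the node is exceptional.

Order the tiles by $\mu(t)$, breaking ties arbitrarily, and number the turns over $t$ from $1$ to $\mu(t)$. Cut the bands of $P$ at the extremities of all lifts and turns. This gives $O(F)$ sub-bands.

Let $\Pi_\tau$ consist of the strips of $S_\tau$ and the following matches. For each tile $t$ with $\mu(t)\geq\tau$, take all sub-bands from the $\tau$-th turn over $t$ to a turn over a tile $t'\geq t$. Since $\mu(t')\geq\tau$, this is a pattern on $A_\tau$, and the relators satisfy it.

\begin{lemma}\label{rank}
We have $\sum_\tau\rk\Pi_\tau\geq F\ell/2-O(F)$.
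\end{lemma}

\begin{proof}
Order the positions compatibly with their tiles. Call a position active in layer $\tau$ if its tile has $\mu(t)\geq\tau$. For each active position, take its slot in the $\tau$-th turn, and keep the edge there if it leads to a slot of a node over a higher position. The pairs kept form a forest on the active positions, contained in $\Pi_\tau$. By tightness, each edge with both slots in nodes is kept in exactly one layer.

Let $\sigma$ be a strip between $r$ and $r'$, with $\mu(r')\leq\mu(r)$. The tiles on its side in $r'$ have $\mu(t)=\mu(r')-\nu_\sigma$. So there are $\nu_\sigma$ layers that contain $\sigma$ and in which this side is inactive. In those layers, all pairs of $\sigma$ can be added to the forest as pendant edges.

Thus the total rank is at least the number of edges of $P$ that lie in lifts or have both slots in nodes. By Lemma~\ref{tiles}(2) and \eqref{bad}, this is $F\ell/2-O(F)$.
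\end{proof}

\begin{lemma}\label{cost}
For every ordering of the components of $S_\tau$, the pattern $\Pi_\tau$ has a description of cost at most $\kappa_\tau$, where
\[
\sum_\tau\bigl(\kappa_\tau-\log(c(S_\tau)!)\bigr)\leq3\lambda F+O(\lambda X)+o(\lambda F).
\]
\end{lemma}

\begin{proof}
The description has four steps, and all costs are summed over the layers. Put $x(t)=\log(F/\mu(t))$ and $x(K)=\log(F/\mu(K))$. These lie between $0$ and $\log F$, and $\log F\leq2\lambda+\log\lambda$.

\smallskip\noindent
Step 1: the strips. We use Lemma~\ref{ribbon}. In all layers together there are $O(F)$ gaps, whose total length is at most the number of loose slots. By concavity, they cost $o(\lambda F)$. Lemma~\ref{strips}(1) gives
\begin{equation}\label{size}
\sum_K\mu(K)(1+E(K))=O(F).
\end{equation}
So, by \eqref{genus}, the genus terms cost $O(F+\lambda X)$. By \eqref{three}, this step costs at most
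\begin{equation}\label{step1}
\lambda(3F-4H-B)+O(\lambda X)+o(\lambda F).
\end{equation}

\smallskip\noindent
Step 2: the tiles with $\mu(t)\geq\tau$, omitting those without letters. One bit for each circle of $S_\tau$ marks those of type (a). Any other tile is an arc of a relator or of a circle of $S_\tau$, and costs $O(\lambda)$. For each tile we also give $\lfloor\log_2\mu(t)\rfloor$. By Lemma~\ref{tiles}(1), the cost is $O(\lambda X)+o(\lambda F)$.

\smallskip\noindent
Step 3: for each tile $t$, the list of tiles $t'>t$ to which its $\tau$-th turn is joined. There are $O(F)$ entries in all. Only $O(F/\mu(t'))$ tiles share the value $\lfloor\log_2\mu(t')\rfloor$, so an entry costs $x(t')+O(\log\lambda)$. Here $x(t')\leq x(t)$. By \eqref{incidence}, the cost is at most
\[
\sum_{\text{contacts}}\min(x(t),x(t'))+\sum_{\text{nodes}}(d-1)x(t)+O(\lambda X)+o(\lambda F),
\]
where $t,t'$ denote the tiles under the nodes concerned.

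In each hole $Y$, choose a rooted spanning forest of the graph of contacts, with the outer curve as a root if it is regular. Charge each contact in the forest to its node farther from the root. That node is exceptional or is a regular inner curve. If $Y$ has $e$ exceptional nodes, then at most $2\max(b(Y)-2,0)+2e$ contacts lie outside the forest. Each of them costs at most $\log F$.

In the terms belonging to regular inner curves, and in those with $d>1$, the tile $t$ is a small circle of some $K$. We replace $x(t)$ by $x(K)$ there. A given $t$ occurs with total coefficient at most $\mu(t)$, and $\mu(t)\log(\mu(K)/\mu(t))\leq\mu(K)$. So the total error is $O(F)$, by \eqref{size}. At most $c(\wt K)$ inner curves lie over $K$. Up to $O(\lambda X)+o(\lambda F)$, the cost of this step is therefore at most
\[
4\lambda H+\sum_K\bigl(c(\wt K)+B_K\bigr)x(K).
\]
We have $\frac12x(K)\leq\lambda+o(\lambda)$, and $c(\wt K)+\frac12B_K\leq\mu(K)+O(X_K)$ by \eqref{genus}. Hence this step costs at most
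\begin{equation}\label{step3}
\lambda(4H+B)+\sum_K\mu(K)x(K)+O(\lambda X)+o(\lambda F).
\end{equation}

\smallskip\noindent
Step 4: the remaining matches. Tiles have at most $\Lambda$ letters, and lists have at most $\Lambda$ entries. So each of the $O(F)$ matches costs $O(\log\Lambda)=o(\lambda)$.

\smallskip
The terms $4H+B$ in \eqref{step1} and \eqref{step3} cancel. It remains to absorb the sum over $K$. Number the components so that $\mu(K_1)\geq\mu(K_2)\geq\cdots$. Each $K_i$ with $\mu(K_i)\geq\tau$ is a component of $S_\tau$, so $\sum_\tau\log(c(S_\tau)!)\geq\sum_i\mu(K_i)\log i$. Using $\log y\leq\log\lambda+y/\lambda$, we get
\[
\sum_K\mu(K)x(K)-\sum_\tau\log(c(S_\tau)!)
\leq\sum_i\mu(K_i)\log\frac{F}{i\,\mu(K_i)}
\leq F\log\lambda+\frac F\lambda\sum_{i\leq F}\frac1i .
\]
This is $o(\lambda F)$, which completes the proof.
\end{proof}

\begin{theorem}\label{hyperbolic}
If $n\leq q^{\ell/2}\ell^{-3-\epsilon}$, then a.a.s.\ $G$ is infinite, torsion-free and hyperbolic, and its presentation complex is aspherical.
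\end{theorem}

\begin{proof}
First let $n=\lfloor q^{\ell/2}\ell^{-3-\epsilon}\rfloor$, and suppose that a tight gluing satisfies \eqref{bad}. Apply Lemma~\ref{typical}(2) to each nonempty layer, with $N=c(S_\tau)!$, and sum. Lemmas~\ref{rank} and~\ref{cost} and the bound \eqref{X} give
\[
\frac{F\ell}2\leq F\Bigl(\frac\ell2-(3+\epsilon)\lambda\Bigr)+3\lambda F+O(\delta\lambda F)+o(\lambda F).
\]
For $\delta$ small in terms of $m$ and $\epsilon$, this is false for all large $\ell$. By Lemma~\ref{local}, $G$ is hyperbolic and its presentation complex is aspherical. In particular, $G$ is torsion-free. The complex has Euler characteristic $1-m+n>1$, so it is not contractible. Thus $G$ is nontrivial, and hence infinite.

For smaller $n$, extend the list of relators to one of the size just considered. The hypothesis of Lemma~\ref{local} passes to the shorter list, and $G$ maps onto the infinite group defined by the longer one.
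\end{proof}

Theorems~\ref{collapse} and~\ref{hyperbolic} together prove the Main Theorem.

\begin{remark}
We do not determine what happens when $n=q^{\ell/2}\ell^{-3+o(1)}$. For even $\ell$, the number of cyclically reduced commutators of length $\ell$ has order $\ell^3q^{\ell/2}$ \cite{Pa19}. So, when $n$ is a constant multiple of $q^{\ell/2}\ell^{-3}$, some relator is a commutator with probability bounded away from zero. Copies of such a relator tile the plane. This suggests that hyperbolicity and infiniteness may behave differently on that finer scale.
\end{remark}

\begin{thebibliography}{DJK+16}

\bibitem[CW13]{CW13} D. Calegari and A. Walker, \emph{Random rigidity in the free group}, Geom. Topol. 17 (2013), 1707--1744.

\bibitem[CCN26]{CCN26} R. Chakraborty, I. Choi and B. Nag, \emph{Counting elements and conjugacy classes of fixed genus in hyperbolic groups}, arXiv:2611.25330.

\bibitem[DJK+16]{DJK16} M. Duchin, K. Jankiewicz, S. C. Kilmer, S. Leli\`evre, J. M. Mackay and A. P. S\'anchez, \emph{A sharper threshold for random groups at density one-half}, Groups Geom. Dyn. 10 (2016), 985--1005.

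\bibitem[Gr93]{Gr93} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge University Press, 1993.

\bibitem[JY26]{JY26} Y. Jeong and S.-G. Youn, \emph{A metric characterization of free unitary quantum groups}, arXiv preprint, November 2026.

\bibitem[LT80]{LT80} R. J. Lipton and R. E. Tarjan, \emph{Applications of a planar separator theorem}, SIAM J. Comput. 9 (1980), 615--627.

\bibitem[LP22]{LP22} Z. Luria and Y. Peled, \emph{On simple connectivity of random $2$-complexes}, Discrete Comput. Geom. 67 (2022).

\bibitem[Ol04]{Ol04} Y. Ollivier, \emph{Sharp phase transition theorems for hyperbolicity of random groups}, Geom. Funct. Anal. 14 (2004), 595--679.

\bibitem[Ol05]{Ol05} Y. Ollivier, \emph{A January 2005 invitation to random groups}, Ensaios Matem\'aticos 10, Sociedade Brasileira de Matem\'atica, 2005.

\bibitem[Pa19]{Pa19} P. S. Park, \emph{Conjugacy growth of commutators}, J. Algebra 526 (2019), 423--458.

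\bibitem[Pr91]{Pr91} S. J. Pride, \emph{Identities among relations of group presentations}, in Group theory from a geometrical viewpoint (Trieste, 1990), World Scientific, 1991, 687--717.

\end{thebibliography}

\end{document}
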